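\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[theorem]

\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fA}{\mathfrak{A}}

\begin{document}
\title{The maximality of HOD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our subject is $\HOD$, and the large cardinal strength needed to make it
compute successor cardinals incorrectly. We show that $\HOD$ has a maximality
property like that of the core model. From this we get consistency strength
lower bounds, and two equiconsistencies, in the range from subcompact cardinals
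to Vop\v{e}nka's principle. No iterability hypothesis is involved. The only
large cardinal assumed in $V$ for the lower bounds is a measurable cardinal, or
just a subtle one.

Suppose that there is no inner model with a Woodin cardinal. Steel \cite{St}
showed that $K^c$ then computes $\alpha^+$ correctly for almost every $\alpha$,
in the sense of a normal measure. This is known as measure one covering.
Schimmerling and Steel \cite[Theorem 3.1]{SS}, extending an argument of Kunen,
showed that $K$ computes the successor of each weakly compact cardinal
correctly. Their proof has two steps. If $(\kappa^+)^K<\kappa^+$, then the part
of $K$ to be measured is so small that a superstrong extender over it can be
found in $V$. And $K$ is maximal: a suitably certified extender which coheres
with $K$ is already in $K$ \cite[Theorem 2.3]{SS}. So $K$ would have too large a
cardinal. We follow the same plan, with $\HOD$ in place of $K$.

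Covering can fail for $\HOD$. Starting from a hyperstrong cardinal, Dobrinen
and Friedman \cite{DF} made measure one covering fail for $\HOD$. Starting from
degrees of supercompactness, Cummings, Friedman and Golshani \cite{CFG} made
$(\alpha^+)^{\HOD}<\alpha^+$ hold for every infinite cardinal $\alpha$, and
Gitik and Merimovich \cite{GM} made every uncountable regular cardinal
measurable in $\HOD$. The problem is whether hypotheses of this size are needed.
The exact strength is asked for in \cite{CFG}.

The lower bounds known to us for failures of covering come from fine structure
(cf.\ \cite{JS}, \cite{JSSS}), and lie below a Woodin limit of Woodin
cardinals. This is not only a defect of the method. Blue, Larson and Sargsyan
\cite{BLS} obtained the statement of \cite{CFG}, together with the failure of
square everywhere, from less than a Woodin limit of Woodin cardinals. They ask
which natural principles imply that there is an inner model with a superstrong
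cardinal.

We settle the problem in the case that there is a subtle cardinal and the
collapsed cardinals of $\HOD$ receive uncountable cofinality. The tool is
Theorem~\ref{max}. It says that an elementary embedding between two models in
$\HOD$ is locally in $\HOD$, provided that the regular cardinals of $\HOD$ which
it moves do not have countable cofinality.

The first application is Theorem~\ref{subcompact}, a form of measure one
covering for $\HOD$. When $\HOD$ satisfies GCH, it says the following. If
$(\alpha^+)^{\HOD}$ is less than $\alpha^+$ and has uncountable cofinality, for
almost every $\alpha$ in the sense of a normal measure, then almost every
$\alpha$ is subcompact in $\HOD$. In particular, $\HOD$ has superstrong
cardinals. Theorem~\ref{supercompact} draws a model with a supercompact cardinal
from a worse failure of covering.

Theorem~\ref{exact} gives the exact strength of the failure considered in
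Theorem~\ref{subcompact}, when it occurs below a subtle cardinal. Under GCH, the
answer lies between a subcompact cardinal and a $\kappa^+$-supercompact cardinal
$\kappa$.

Theorem~\ref{vp} treats the extreme case. It says that Vop\v{e}nka's principle
is equiconsistent with the existence of a measurable cardinal below which
countable sets of ordinals are ordinal definable and the successors of
inaccessible cardinals are reflection points of $\HOD$.

The proof of Theorem~\ref{max} rests on Solovay's method of recovering the range
of an embedding from stationary sets \cite{So}. Woodin \cite{W} used this method
to show that $\HOD$ absorbs extenders, assuming an extendible cardinal and the
HOD Hypothesis. The stationary sets we use are constructed by an argument of
Goldberg \cite{G1}. The closest results we know of are in \cite{G2} and
\cite{GS}. In the first, Goldberg gives a condition under which an
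$\omega$-strongly measurable cardinal is locally supercompact in $\HOD$. In the
second, Goldberg and Sargsyan derive local supercompactness in $\HOD$ from the
\emph{correct} computation of certain successor cardinals of a Nairian model.
Lower bounds in this range have also been obtained by assuming iterability
\cite{NS}, and by assuming that the universe is a forcing extension of a special
kind \cite{AH}, \cite{VW}.

We do not determine the strength of the failure of measure one covering when the
collapsed cardinals have countable cofinality. Nor do we determine the strength
of the bare statement of \cite{CFG}. Section~\ref{section-omega} explains why
these cases are different.

Cardinalities, cofinalities and successors without a superscript are computed in
$V$. Inner models satisfy $\ZFC$.

\section{Maximality}

Let $\sigma$ be an ordinal of uncountable cofinality. A subset of $\sigma$ is
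$\omega$-club if it is unbounded in $\sigma$ and closed under suprema of
increasing $\omega$-sequences. The intersection of two $\omega$-club sets is
$\omega$-club. We call a subset of $\sigma$ \emph{positive} if it meets every
$\omega$-club subset of $\sigma$. The following notion is from \cite{G1}.

\begin{definition}\label{amenable}
An inner model $N$ is {\bf $\omega$-club amenable} iff for every ordinal
$\sigma$ of uncountable cofinality,
$$\{X\in N \mid X \mbox{ is a positive subset of } \sigma\}\in N.$$
\end{definition}

$\HOD$ is $\omega$-club amenable, since the displayed set is ordinal definable.
So is $\HOD_x$, for every set of ordinals $x$.

\begin{definition}\label{certificate}
Let $\kappa\leq\rho$ be ordinals with $\cf(\rho)>\omega$. A
{\bf $(\kappa,\rho)$-certificate} is a sequence
$s=\langle s_\xi\mid\xi<\rho\rangle$ of subsets of $\rho$ such that
\begin{list}{}{}
\item[(a)] each $s_\xi$ has order type $<\kappa$,
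\item[(b)] $s_\xi\cap\xi$ is cofinal in $\xi$ whenever $\cf(\xi)=\omega$, and
\item[(c)] for each $\beta<\rho$, the set $\{\xi<\rho\mid\beta\in s_\xi\}$ is
positive.
\end{list}
\end{definition}

We can now state the maximality theorem. The requirement that $Q\in N$ plays the
part which coherence plays in \cite{SS}.

\begin{theorem}\label{max}
Let $N$ be an $\omega$-club amenable inner model, and let $\kappa\leq\rho$ be
regular cardinals of $N$. Suppose that no regular cardinal of $N$ in the
interval $[\kappa,\rho]$ has countable cofinality. Then:
\begin{list}{}{}
\item[(1)] There is a $(\kappa,\rho)$-certificate in $N$.
\item[(2)] Let $P,Q\in N$ be transitive models of $\ZFC^-$ such that $P$
contains a $(\kappa,\rho)$-certificate. Let $\pi:P\to Q$ be an elementary
embedding with critical point $\kappa$. Then $\pi\res x\in N$ for every $x\in P$
such that $P\models|x|\leq\rho$.
\end{list}
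\end{theorem}

Note that $\rho$ need not be a cardinal in $V$. In our applications it will have
cardinality $\kappa$.

\begin{proof}[Proof of Theorem~\ref{max}]
By hypothesis, $\cf(\rho)>\omega$. Let $A$ be the set of limit ordinals
$\xi<\rho$ with $\cf^N(\xi)<\kappa$. If $\xi<\rho$ and $\cf(\xi)=\omega$, then
$\cf^N(\xi)$ is a regular cardinal of $N$ which is less than $\rho$ and has
countable cofinality, so $\xi\in A$. Fix $\langle c_\xi\mid\xi\in A\rangle\in N$
such that $c_\xi$ is a cofinal subset of $\xi$ of order type $<\kappa$.

\begin{lemma}\label{max1}
For every $\gamma<\rho$, there is $\gamma'<\rho$ such that the set
$\{\xi\in A\mid c_\xi\cap[\gamma,\gamma')\neq\emptyset\}$ is positive.
\end{lemma}

\begin{proof}
Let $\langle\gamma_i\mid i<\cf(\rho)\rangle$ be increasing, continuous and
cofinal in $\rho$. Suppose that $\cf(i)=\omega$ and $\gamma_i>\gamma$. Then
$\gamma_i\in A$, and $c_{\gamma_i}$ meets $[\gamma,\gamma_{i'})$ for some
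$i'<i$. By Fodor's lemma, one $i'$ works for a stationary set of such $i$. The
corresponding ordinals $\gamma_i$ form a positive subset of $\rho$, so
$\gamma'=\gamma_{i'}$ is as required.
\end{proof}

Let $h(\gamma)$ be the least $\gamma'$ as in Lemma~\ref{max1}. Then
$h(\gamma)>\gamma$, and $h\in N$ because $N$ is $\omega$-club amenable. Put
$\varepsilon_0=0$ and $\varepsilon_{\beta+1}=h(\varepsilon_\beta)$, and take
suprema at limits. This recursion takes place in $N$, where $\rho$ is regular.
So $\varepsilon_\beta<\rho$ for all $\beta<\rho$. For $\xi\in A$, let
$$s_\xi=c_\xi\cup\{\beta<\rho\mid
c_\xi\cap[\varepsilon_\beta,\varepsilon_{\beta+1})\neq\emptyset\},$$
and let $s_\xi=\emptyset$ for other $\xi<\rho$. The intervals
$[\varepsilon_\beta,\varepsilon_{\beta+1})$ are disjoint, so $|s_\xi|^N<\kappa$.
This gives clause (a) of Definition~\ref{certificate}. Clause (b) holds by the
choice of $c_\xi$, and clause (c) by the choice of $h$. We have proved (1), by
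the argument from \cite{G1} mentioned in the introduction.

Now let $\pi:P\to Q$ be as in (2), and let $s\in P$ be any
$(\kappa,\rho)$-certificate. Put $\sigma=\sup\pi[\rho]$ and $t=\pi(s)$. Then
$\cf(\sigma)=\cf(\rho)>\omega$ and $t\in N$. By clause (a),
\begin{equation}\label{image}
t_{\pi(\xi)}=\pi(s_\xi)=\pi[s_\xi]
\end{equation}
for all $\xi<\rho$.

\begin{lemma}\label{max2}
$\pi[\rho]$ is $\omega$-club in $\sigma$. Moreover, if $X$ is a positive subset
of $\rho$, then $\pi[X]$ is a positive subset of $\sigma$.
\end{lemma}

\begin{proof}
Suppose that $\xi<\rho$ has countable cofinality. By clause (b) and
elementarity, $\pi(s_\xi)\cap\pi(\xi)$ is cofinal in $\pi(\xi)$. By
(\ref{image}), it follows that $\pi$ is continuous at $\xi$. Hence $\pi[\rho]$
is $\omega$-club in $\sigma$.

If $D$ is $\omega$-club in $\sigma$, then so is $D\cap\pi[\rho]$. By the
continuity just proved, $\pi^{-1}[D]$ is $\omega$-club in $\rho$. So it meets
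$X$, and therefore $D$ meets $\pi[X]$.
\end{proof}

\begin{lemma}\label{max3}
Let $\eta<\sigma$. Then $\eta\in\pi[\rho]$ iff
$T_\eta=\{\zeta<\sigma\mid\eta\in t_\zeta\}$ is a positive subset of $\sigma$.
\end{lemma}

\begin{proof}
If $\eta=\pi(\beta)$, then $T_\eta$ includes the image under $\pi$ of
$\{\xi<\rho\mid\beta\in s_\xi\}$. This image is positive by clause (c) and
Lemma~\ref{max2}. Conversely, if $T_\eta$ is positive, then it meets
$\pi[\rho]$. So $\eta\in t_{\pi(\xi)}$ for some $\xi<\rho$, and
$\eta\in\pi[\rho]$ by (\ref{image}).
\end{proof}

The sequence $\langle T_\eta\mid\eta<\sigma\rangle$ is in $N$. By
Lemma~\ref{max3} and amenability, $\pi[\rho]\in N$. Hence its increasing
enumeration $\pi\res\rho$ is in $N$. Finally, if $e\in P$ maps $\rho$ onto $x$,
then
$$\pi\res x=\{\langle e(\xi),\pi(e)(\pi(\xi))\rangle\mid\xi<\rho\}.$$
This set is in $N$, since $e$, $\pi(e)$ and $\pi\res\rho$ are.
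\end{proof}

\section{Applications of maximality}

In \cite{SS}, the embedding to which maximality is applied comes from weak
compactness. Ours will come from subtlety, which allows us to put the target
model inside $N$.

Let $\delta$ be a regular uncountable cardinal. Recall that $S\subseteq\delta$
is \emph{subtle} iff for every club $C\subseteq\delta$ and every sequence
$\langle B_\alpha\mid\alpha\in S\rangle$ with $B_\alpha\subseteq\alpha$, there
are $\alpha<\beta$ in $S\cap C$ with $B_\alpha=B_\beta\cap\alpha$. The
intersection of a subtle set with a club is subtle. If $\delta$ itself is
subtle, then $\delta$ is inaccessible and the set of inaccessible cardinals
below $\delta$ is subtle. Every set in a normal measure on $\delta$ is subtle.
(Cf.\ \cite{Bau}.)

For a cardinal $\alpha$, we write $r(\alpha)$ for the least regular cardinal
$\geq 2^\alpha$.

\begin{definition}\label{thin}
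Let $N$ be an inner model and $\alpha$ an inaccessible cardinal. Let
$c_N(\alpha)$ be the least regular cardinal of $N$ above $\alpha$ which either
has countable cofinality or equals $\alpha^+$. We say that $N$ is {\bf thin} at
$\alpha$ iff $r(\alpha)^N<c_N(\alpha)$.
\end{definition}

If $N$ satisfies $2^\alpha=\alpha^+$, then $N$ is thin at $\alpha$ iff
$(\alpha^+)^N$ is less than $\alpha^+$ and has uncountable cofinality.

Following Jensen, $\beta$ is \emph{subcompact} iff for every
$A\subseteq H(\beta^+)$, there are $\alpha<\beta$,
$\bar A\subseteq H(\alpha^+)$, and an elementary embedding
$$\pi:(H(\alpha^+),\in,\bar A)\to(H(\beta^+),\in,A)$$
with critical point $\alpha$. Any such $\alpha$ is $1$-extendible, and hence
superstrong; see \cite[\S26]{K}.

\begin{theorem}\label{subcompact}
Let $N$ be an $\omega$-club amenable inner model, and let $\delta$ be a regular
uncountable cardinal. Let $S$ be the set of inaccessible $\alpha<\delta$ such
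that $N$ is thin at $\alpha$ but $\alpha$ is not subcompact in $N$. Then $S$ is
not subtle.
\end{theorem}

Thus, if $\HOD$ is thin at every inaccessible cardinal below some subtle
cardinal, then $\HOD$ has a subcompact cardinal.

\begin{proof}[Proof of Theorem~\ref{subcompact}]
We begin with a lemma which will also be used later. By an
\emph{$\alpha$-structure} we mean a structure $(X,\in,A)$ such that $X$ is
transitive, $\alpha\in X$, and $A\subseteq X$.

\begin{lemma}\label{embedding}
Let $N$ be $\omega$-club amenable, and let $S$ be any subtle set of inaccessible
cardinals. For $\alpha\in S$, let $\fA_\alpha=(X_\alpha,\in,A_\alpha)$ be an
$\alpha$-structure in $N$. Suppose that for each $\alpha\in S$, there is a
regular cardinal $\rho_\alpha$ of $N$ with
$$|X_\alpha|^N\leq\rho_\alpha<c_N(\alpha).$$
Then there are $\alpha<\beta$ in $S$ and an elementary embedding
$\pi:\fA_\alpha\to\fA_\beta$ such that $\crit(\pi)=\alpha$, $\pi(\alpha)=\beta$,
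and $\pi\in N$.
\end{lemma}

\begin{proof}
Let $\alpha\in S$. No regular cardinal of $N$ in $[\alpha,\rho_\alpha]$ has
countable cofinality, so Theorem~\ref{max}(1) gives an
$(\alpha,\rho_\alpha)$-certificate $s^\alpha\in N$. Let $e_\alpha\in N$ map
$\rho_\alpha$ onto $X_\alpha$. By the L\"owenheim--Skolem theorem in $N$, there
is a transitive model $P_\alpha\in N$ of $\ZFC^-$ such that
$$\fA_\alpha,\ s^\alpha,\ e_\alpha\in P_\alpha
\quad\mbox{and}\quad |P_\alpha|^N=\rho_\alpha.$$

Since $\rho_\alpha<\alpha^+$, the model $P_\alpha$ has cardinality $\alpha$ in
$V$. Choose a bijection $b_\alpha:\alpha\to P_\alpha$ such that
$b_\alpha(2\cdot\xi)=\xi$ for all $\xi<\alpha$, $b_\alpha(1)=\alpha$, and
$b_\alpha(3)=\fA_\alpha$. Let $B_\alpha\subseteq\alpha$ be the set of G\"odel
codes of the tuples $\langle\varphi,\xi_1,\dots,\xi_k\rangle$ such that
$$P_\alpha\models\varphi[b_\alpha(\xi_1),\dots,b_\alpha(\xi_k)].$$

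By subtlety, there are $\alpha<\beta$ in $S$ with $B_\alpha=B_\beta\cap\alpha$.
Then $j=b_\beta\circ b_\alpha^{-1}$ is an elementary embedding of $P_\alpha$
into $P_\beta$. It is the identity on $\alpha$, and it maps $\alpha$ to $\beta$
and $\fA_\alpha$ to $\fA_\beta$. So $\pi=j\res X_\alpha$ is an elementary
embedding of $\fA_\alpha$ into $\fA_\beta$. By Theorem~\ref{max}(2), $\pi\in N$.
\end{proof}

Now suppose that the set $S$ of the theorem is subtle. For each $\beta\in S$,
pick $A_\beta\in N$ which witnesses that $\beta$ is not subcompact in $N$, and
put
$$\fA_\beta=(H(\beta^+)^N,\in,A_\beta).$$
In $N$, this structure has cardinality $2^\beta$. Since $N$ is thin at $\beta$,
Lemma~\ref{embedding} applies with $\rho_\beta=r(\beta)^N$. It gives
$\alpha<\beta$ in $S$ and an elementary embedding of $\fA_\alpha$ into
$\fA_\beta$ which has critical point $\alpha$ and belongs to $N$. This
contradicts the choice of $A_\beta$.
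\end{proof}

Since the sets in a normal measure are subtle, we have the following version of
measure one covering.

\begin{corollary}\label{measureone}
Let $U$ be a normal measure on $\kappa$. Then for $U$-almost every $\alpha$,
either $\HOD$ is not thin at $\alpha$, or $\alpha$ is subcompact in $\HOD$. In
particular, if $\HOD$ satisfies GCH and has no subcompact cardinal, then for
$U$-almost every $\alpha$,
$$(\alpha^+)^{\HOD}=\alpha^+\quad\mbox{or}\quad
\cf\big((\alpha^+)^{\HOD}\big)=\omega.$$
\end{corollary}

The larger $c_N(\alpha)$ is from the point of view of $N$, the more
Lemma~\ref{embedding} gives. Our next application reaches supercompactness.

\begin{theorem}\label{supercompact}
Let $\delta$ be a subtle cardinal. Suppose that every countable subset of
$\delta$ is ordinal definable, and that $\alpha^+$ is inaccessible in $\HOD$ for
every inaccessible $\alpha<\delta$. Then for some inaccessible $\beta<\delta$,
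$$V_{\beta^+}\cap\HOD\models
\ZFC+\mbox{``$\beta$ is supercompact''}.$$
\end{theorem}

The hypothesis on $\alpha^+$ follows from a familiar regularity property, namely
that no $\alpha^+$-sequence of distinct subsets of $\alpha$ is ordinal definable
from a subset of $\alpha$. For if $\alpha^+$ is not inaccessible in $\HOD$, then
$\HOD$ has an $\alpha^+$-sequence of distinct subsets of some
$\gamma\in[\alpha,\alpha^+)$. A wellorder of $\alpha$ of type $\gamma$ turns
this into a sequence of the forbidden kind.

\begin{proof}[Proof of Theorem~\ref{supercompact}]
Write $H_\xi$ for $V_\xi\cap\HOD$. Every ordinal below $\delta$ of countable
cofinality has countable cofinality in $\HOD$. So $c_{\HOD}(\alpha)=\alpha^+$
for every inaccessible $\alpha<\delta$.

By a theorem of Magidor \cite[22.10]{K}, $\beta$ is supercompact iff for every
$\theta>\beta$, there are $\bar\theta<\beta$ and an elementary embedding
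$\pi:V_{\bar\theta}\to V_\theta$ with $\pi(\crit(\pi))=\beta$. Suppose that the
theorem fails. For each inaccessible $\beta<\delta$, pick
$\theta_\beta\in(\beta,\beta^+)$ at which Magidor's condition fails in
$H_{\beta^+}$, and put $\fA_\beta=(H_{\theta_\beta},\in,\emptyset)$.

Since $\beta^+$ is inaccessible in $\HOD$, Lemma~\ref{embedding} applies. It
gives $\alpha<\beta$ and an elementary embedding
$\pi:H_{\theta_\alpha}\to H_{\theta_\beta}$ in $\HOD$ with $\crit(\pi)=\alpha$
and $\pi(\alpha)=\beta$. But $\theta_\alpha<\alpha^+<\beta$ and
$\pi\in H_{\beta^+}$. This contradicts the choice of $\theta_\beta$.
\end{proof}

\section{A subtlety property}

The conclusion of Lemma~\ref{embedding} is itself a large cardinal property. It
turns out to be exactly what is needed to force the hypothesis.

\begin{definition}\label{rsubtle}
An inaccessible cardinal $\delta$ is {\bf $r$-subtle} iff the following holds.
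Let $C\subseteq\delta$ be club. For each inaccessible $\alpha<\delta$, let
$\fA_\alpha$ be an $\alpha$-structure of cardinality $\leq r(\alpha)$. Then
there are inaccessible $\alpha<\beta$ in $C$ and an elementary embedding
$\pi:\fA_\alpha\to\fA_\beta$ with $\crit(\pi)=\alpha$ and $\pi(\alpha)=\beta$.
\end{definition}

An $r$-subtle cardinal is Mahlo. By the last paragraph of the proof of
Theorem~\ref{subcompact}, it is a stationary limit of subcompact cardinals.

On the other hand, if $\kappa$ is $r(\kappa)$-supercompact, then $\kappa$ is
$r$-subtle. To see this, let $j:V\to M$ witness the supercompactness, and let
$\fA^*$ be the $\kappa$-th structure on the image of the given sequence. Then
$j\res\fA^*\in M$. So for almost every $\alpha$, in the sense of the normal
measure derived from $j$, there is an embedding of $\fA_\alpha$ into $\fA^*$
with critical point $\alpha$ which maps $\alpha$ to $\kappa$. Fix such an
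inaccessible $\alpha\in C$. The embedding is in $M$, so $\fA_\alpha$ embeds in
the same way into $\fA_\beta$ for almost every $\beta$.

\begin{theorem}\label{exact}
The following statements are equiconsistent over $\ZFC$.
\begin{list}{}{}
\item[(1)] There is a subtle cardinal $\delta$ such that $\HOD$ is thin at every
inaccessible $\alpha<\delta$.
\item[(2)] There is an $r$-subtle cardinal.
\end{list}
In fact, if $\delta$ is as in (1), then $\delta$ is $r$-subtle in $\HOD$. And if
$\delta$ is $r$-subtle, then $\delta$ is as in (1) in a forcing extension.
\end{theorem}

The forcing is of the kind used in \cite{DF}. By a \emph{collapsing iteration}
we mean an Easton support iteration $\bP$ of set length which is trivial off a
set $D$ of inaccessible cardinals, and which at stage $\alpha\in D$ forces with
either $\Col(\alpha,\theta_\alpha)$ or $\Col(\alpha,{<}\theta_\alpha)$. Here
$\theta_\alpha>\alpha$ is a regular cardinal of $V$ which is fixed in advance,
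and $\theta_\gamma<\alpha$ whenever $\gamma<\alpha$ are both in $D$. We identify
a condition with its restriction to its support. The following facts are
standard.

\begin{list}{}{}
\item[(F1)] A collapsing iteration $\bP$ is countably closed, and it preserves
the inaccessibility of the members of $D$. If $\alpha\in D$, then $\bP$ factors
as $\bP_{\alpha+1}*\dot{\mathbb R}$, where $\dot{\mathbb R}$ is forced to be
closed under descending sequences whose length is less than the next member of
$D$. If $\delta$ is Mahlo and every $\theta_\alpha$ is less than $\delta$, then
$\bP$ has the $\delta$-chain condition. (Cf.\ \cite{Cu}.)
\item[(F2)] A collapsing iteration is cone homogeneous. Hence
$\HOD^{V[G]}\subseteq V$ whenever $G$ is generic for it. (Cf.\ \cite{DF}.)
\item[(F3)] For every set of ordinals $A$ and cardinal $\chi$, there is a
forcing which adds no $\chi$-sequences of ordinals, and after which $A$ is
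ordinal definable in every further extension by a forcing of size $\leq\chi$.
This is McAloon's coding of $A$ into the continuum function above $\chi$.
(Cf.\ \cite{Mc}.)
\end{list}

\begin{proof}[Proof of Theorem~\ref{exact}]
Let $\delta$ be as in (1). Suppose that we are given, in $\HOD$, a club $C$ and
structures $\fA_\alpha$ as in Definition~\ref{rsubtle}. Apply
Lemma~\ref{embedding} to the set of those $\alpha\in C$ which are inaccessible
in $V$, with $\rho_\alpha=r(\alpha)^{\HOD}$. This shows that $\delta$ is
$r$-subtle in $\HOD$.

Now let $\delta$ be $r$-subtle. Being $r$-subtle depends only on $V_{\delta+1}$.
So by (F3), we may assume that $V_\delta$ is included in the $\HOD$ of every
extension by a forcing of size $\leq\delta$. Let $\bP$ be the collapsing
iteration which forces with $\Col(\alpha,r(\alpha))$ at every inaccessible
$\alpha<\delta$, where $r$ is computed in $V$. Let $G$ be generic for $\bP$.

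By (F2), the sets of rank $<\delta$ in $\HOD^{V[G]}$ are exactly those of $V$.
By (F1), the inaccessible cardinals below $\delta$ are the same in $V$ and
$V[G]$, and every uncountable regular cardinal of $V$ has uncountable cofinality
in $V[G]$. Each $r(\alpha)$ is collapsed to $\alpha$. Therefore, in $V[G]$,
$\HOD$ is thin at every inaccessible $\alpha<\delta$. It remains to prove the
following.

\begin{lemma}\label{exact1}
$\delta$ is subtle in $V[G]$.
\end{lemma}

\begin{proof}
Suppose that $p\in\bP$ forces that $\dot C$ is club in $\delta$, and that
$\dot B_\alpha\subseteq\alpha$ for all $\alpha<\delta$. We may assume that the
trivial condition forces this. By the chain condition, there is a club $C\in V$
which is forced to be included in $\dot C$. We may take $\min(C)$ to be above
the support of $p$.

Let $\alpha<\delta$ be inaccessible. By (F1), the part of $\bP$ beyond stage
$\alpha$ is closed under $\alpha$-sequences. So there are a condition
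$q_\alpha\in\bP$ and a nice $\bP_{\alpha+1}$-name $\dot E_\alpha$ for a subset
of $\alpha$ such that $q_\alpha$ is supported in an interval
$(\alpha,\gamma_\alpha)$ with $\gamma_\alpha<\delta$, and
$$q_\alpha\Vdash\dot B_\alpha=\dot E_\alpha.$$
Shrink $C$ so that $\gamma_\alpha<\beta$ whenever $\alpha<\beta$ and
$\beta\in C$.

We have $\bP_\alpha\subseteq V_\alpha$ and $r(\alpha)^\alpha=r(\alpha)$. So,
using nice names at stage $\alpha$, we may take $\bP_{\alpha+1}$ to have
hereditary cardinality $r(\alpha)$. Choose a transitive model $X_\alpha$ of
$\ZFC^-$ of cardinality $r(\alpha)$ which contains $V_\alpha$, $r(\alpha)$, and
the triple $a_\alpha=\langle\bP_\alpha,\bP_{\alpha+1},\dot E_\alpha\rangle$. Put
$\fA_\alpha=(X_\alpha,\in,\{a_\alpha\})$.

Since $\delta$ is $r$-subtle, there are inaccessible $\alpha<\beta$ in $C$ and
an elementary embedding $\pi:X_\alpha\to X_\beta$ with $\crit(\pi)=\alpha$,
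$\pi(\alpha)=\beta$ and $\pi(a_\alpha)=a_\beta$. Note that $\pi$ is the identity
on $V_\alpha$.

Let $G_\beta$ be generic for $\bP_\beta$, and let $G_\alpha*g$ be its
restriction to $\bP_{\alpha+1}$. Since $\pi[G_\alpha]=G_\alpha\subseteq G_\beta$,
the map $\pi$ lifts to
$$\pi':X_\alpha[G_\alpha]\to X_\beta[G_\beta].$$
The set $\pi'[g]$ belongs to $V[G_\beta]$. It is a directed subset of
$\Col(\beta,r(\beta))$, and it has cardinality at most $r(\alpha)<\beta$. So its
union $m$ is a condition. If $g'$ is generic for stage $\beta$ and $m\in g'$,
then $\pi'$ lifts further to an embedding of $X_\alpha[G_\alpha*g]$ into
$X_\beta[G_\beta*g']$. This embedding has critical point $\alpha$, and it maps
the value $E_\alpha$ of $\dot E_\alpha$ to the value $E_\beta$ of
$\dot E_\beta$. Hence $E_\alpha=E_\beta\cap\alpha$.

Let $\dot m$ be a $\bP_\beta$-name for $m$, regarded as a condition with support
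$\{\beta\}$. The conditions $p$, $q_\alpha$, $\dot m$ and $q_\beta$ have their
supports in the disjoint intervals $[0,\alpha)$, $(\alpha,\beta)$, $\{\beta\}$
and $(\beta,\delta)$. Their union is a condition below $p$. It forces that
$\alpha,\beta\in\dot C$ and $\dot B_\alpha=\dot B_\beta\cap\alpha$.
\end{proof}

This proves Theorem~\ref{exact}.
\end{proof}

\section{Vop\v{e}nka's principle}

Vop\v{e}nka's principle, VP, is the scheme which says that every definable
proper class of structures of the same type has two distinct members, one of
which embeds elementarily into the other. Parameters are allowed in the
definition.

If $0^\#$ exists, then $L_\lambda\prec L$ for every uncountable cardinal
$\lambda$. We consider the analogous statement for $\HOD$, restricted to
successors of inaccessible cardinals. As before, $H_\xi=V_\xi\cap\HOD$. For
$n\geq1$, let $T_n$ be the statement that there is a measurable cardinal
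$\kappa$ such that
\begin{list}{}{}
\item[(a)] every countable subset of $\kappa$ is ordinal definable, and
\item[(b)] $H_{\alpha^+}\prec_{\Sigma_n}H_\kappa$ for every inaccessible
$\alpha<\kappa$.
\end{list}

\begin{theorem}\label{vp}
The theory $\ZFC+\{T_n\mid n\geq1\}$ is equiconsistent with $\ZFC+\mathrm{VP}$.
The same is true if ``measurable'' is replaced by ``subtle'' in each $T_n$.
\end{theorem}

The models constructed in the proof also satisfy the hypothesis of
Theorem~\ref{supercompact}. In them, $\HOD$ is thin at every inaccessible
cardinal below a measurable cardinal.

\begin{proof}[Proof of Theorem~\ref{vp}]
Measurable cardinals are subtle, and $T_{n+1}$ implies $T_n$. So by compactness,
the next two lemmas are enough.

\begin{lemma}\label{vp1}
Suppose that $\kappa$ is subtle and satisfies (a) and (b). Then $H_\kappa$ is a
model of $\ZFC$ and of VP for $\Sigma_n$-definable classes.
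\end{lemma}

\begin{proof}
$H_\kappa$ satisfies $\ZFC$ because $\kappa$ is inaccessible. Let
$\alpha<\kappa$ be inaccessible. By (a), $c_{\HOD}(\alpha)=\alpha^+$. If
$\xi<\alpha^+$, then the statement that $H_\xi$ is in bijection with an ordinal
is $\Sigma_1$ in the parameter $H_\xi$. So it holds in $H_{\alpha^+}$, by (b).
Hence $\alpha^+$ is inaccessible in $\HOD$.

Let $\mathcal C$ be a proper class, in the sense of $H_\kappa$, of structures of
type $\tau$. Suppose that $\mathcal C$ is $\Sigma_n$-definable over $H_\kappa$
from $z$. Let $S$ be the set of inaccessible $\alpha<\kappa$ with
$z,\tau\in V_\alpha$. For each $\alpha\in S$, clause (b) gives a structure
$M_\alpha\in\mathcal C\cap H_{\alpha^+}$ of rank $>\alpha$. Put
$\theta_\alpha=\mathrm{rank}(M_\alpha)+\omega$ and
$$\fA_\alpha=(H_{\theta_\alpha},\in,\{M_\alpha\}).$$

By Lemma~\ref{embedding}, there are $\alpha<\beta$ in $S$ and an elementary
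embedding $\pi:\fA_\alpha\to\fA_\beta$ in $\HOD$ with critical point $\alpha$.
Then $\pi(M_\alpha)=M_\beta$, and $\pi$ fixes every formula of type $\tau$. So
$\pi$ restricts to an elementary embedding of $M_\alpha$ into $M_\beta$, and
this embedding is in $H_\kappa$. The two structures are distinct, since
$$\mathrm{rank}(M_\alpha)<\alpha^+<\beta<\mathrm{rank}(M_\beta).\qedhere$$
\end{proof}

\begin{lemma}\label{vp2}
For each $n\geq 1$, VP implies that $T_n$ holds in a forcing extension.
\end{lemma}

\begin{proof}
Recall from \cite{Ba} that $\kappa$ is $C^{(n)}$-extendible iff for every
$\eta>\kappa$, there is an elementary embedding $i:V_\eta\to V_{\eta'}$ with
critical point $\kappa$ such that $i(\kappa)>\eta$ and
$V_{i(\kappa)}\prec_{\Sigma_n}V$. Bagaria shows there that VP gives a proper
class of such cardinals, and that each of them is inaccessible and
$\Sigma_n$-correct. Fix three of them, $\kappa<\theta<\eta$, and an embedding
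$i$ as above. Then $V_\theta\prec_{\Sigma_n}V_{i(\kappa)}$.

By the elementarity of $i$, for each $\alpha<\kappa$ there is a least
inaccessible $\theta_\alpha\in(\alpha,\kappa)$ such that
$V_{\theta_\alpha}\prec_{\Sigma_n}V_\kappa$. Let
$$\theta_\kappa=i(\langle\theta_\alpha\mid\alpha<\kappa\rangle)(\kappa).$$
Then $\theta_\kappa$ is inaccessible and $\kappa<\theta_\kappa\leq\theta$.

From now on we use only $i$ and these ordinals. So by (F3), with
$\chi=|V_{\eta'}|$, we may assume that $V_\kappa$ is included in the $\HOD$ of
every extension by a forcing of size $\leq\theta$.

Define $D\subseteq\kappa+1$ by recursion. Put $\alpha\in D$ iff $\alpha$ is
inaccessible and $\theta_\gamma<\alpha$ for all $\gamma\in D\cap\alpha$. Note
that $\kappa\in D$. Let $\bP_{\kappa+1}$ be the collapsing iteration which
forces with $\Col(\alpha,{<}\theta_\alpha)$ at each $\alpha\in D$. Let $G*g$ be
generic for it, where $g$ is the generic at stage $\kappa$.

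By (F2), $H_\kappa$ as computed in $V[G*g]$ is the $V_\kappa$ of the ground
model. Clause (a) follows by countable closure. In $V[G*g]$, each $\alpha\in D$
is inaccessible and $\alpha^+=\theta_\alpha$. Every other inaccessible cardinal
of $V$ below $\kappa$ lies in an interval $(\gamma,\theta_\gamma]$ with
$\gamma\in D$, so it is no longer inaccessible. Clause (b) now follows from the
choice of the $\theta_\alpha$.

We must see that $\kappa$ is measurable in $V[G*g]$. The iteration
$i(\bP_{\kappa+1})$ is a collapsing iteration in $V$. It factors as
$$\bP_{\kappa+1}*\dot{\mathbb R}*\Col(i(\kappa),{<}i(\theta_\kappa)),$$
and by (F1), the last two factors together add no new $\theta_\kappa$-sequences
of ordinals.

Let $G'$ be generic for $\mathbb R$ over $V[G*g]$. Since $i[G]=G$, the map $i$
lifts to
$$i:V_\eta[G]\to V_{\eta'}[G*g*G'].$$
The set $i[g]$ belongs to the model on the right. It is a directed subset of the
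last factor, and it has cardinality $\theta_\kappa<i(\kappa)$. So its union is a
condition. Forcing below this condition, we lift $i$ to $V_\eta[G*g]$. Let
$$U=\{X\in V[G*g]\mid X\subseteq\kappa\mbox{ and }\kappa\in i(X)\}.$$
Since $2^\kappa=\theta_\kappa$ in $V[G*g]$, the last two factors could not have
added $U$. So $U\in V[G*g]$, and it is a normal measure on $\kappa$ there.
\end{proof}

This proves Theorem~\ref{vp}.
\end{proof}

\section{Countable cofinality}\label{section-omega}

We end with some remarks on our hypotheses.

A Mahlo cardinal cannot take the place of the subtle cardinal. Let $\delta$ be
Mahlo in $L$, and force over $L$ with the iteration in the proof of
Theorem~\ref{exact}. In the extension, $\delta$ is still Mahlo, $\HOD=L$, and
$L$ is thin at every inaccessible $\alpha<\delta$.

For $\omega$-club amenable models in general, the assumption on cofinalities
cannot be dropped either. Suppose that there is a proper class of Woodin
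cardinals, and let $N=C(\mathtt{aa})$ be the model constructed from stationary
logic. Then $N$ is $\omega$-club amenable. Every uncountable regular cardinal is
measurable in $N$, and $N$ has no inner model with a Woodin cardinal. (Cf.\
\cite{KMV} and \cite{MV}.) So $r(\alpha)^N<\alpha^+$ for every inaccessible
$\alpha$, although $N$ has no subcompact cardinal.

We do not know whether $\HOD$ can behave in this way. That is, we do not know
whether the failure of measure one covering for $\HOD$, with no further
assumption, implies the consistency of a superstrong cardinal. The results of
\cite{BLS} suggest that it may not. Corollary~\ref{measureone} shows what a
model built from less than a superstrong cardinal would have to look like. If
its $\HOD$ satisfies GCH, then for almost every $\alpha$ at which covering
fails, $(\alpha^+)^{\HOD}$ must have countable cofinality.

\end{document}
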